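\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\LG}{\check G}
\newcommand{\LB}{\check B}
\newcommand{\LT}{\check T}
\newcommand{\LP}{\check P}
\newcommand{\LL}{\check L}
\newcommand{\LU}{\check U}
\newcommand{\Gt}{\widetilde G}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\Zet}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\bu}{\bullet}
\newcommand{\con}{\mathrm{con}}
\newcommand{\Ltimes}{\overset{\rm L}{\times}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
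\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\LMod}{LMod}
\DeclareMathOperator{\RMod}{RMod}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\add}{add}

\title[Two realizations of parahoric Hecke categories]
{On two geometric realizations of parahoric Hecke categories over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Bezrukavnikov's coherent description of the affine Hecke category to all parahoric subgroups of $G(O)$ and all partial Whittaker conditions. The monodromy is arbitrary, and the coefficients may be $\Zet$ or a field of any characteristic. The category of sheaves on the loop group defined by two such conditions is identified with a category of coherent sheaves on a derived partial Steinberg variety of the dual group, compatibly with all convolutions. This proves the integral form of Bezrukavnikov's parabolic conjecture, which Chen and Dhillon established in characteristic zero. When the center of $G$ is disconnected the statement involves a twist by a central character, and we show that the twist cannot be omitted. The starting point is the Iwahori level equivalence of Dhillon and Taylor.
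\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the result}

\subsection{The affine Hecke category and its parabolic versions}
Let $G\supset B\supset T$ be a connected complex reductive group, a Borel subgroup and a maximal torus. Put $O=\mathbb C[[t]]$ and $F=\mathbb C((t))$. Write $I\subset G(O)$ for the Iwahori subgroup attached to $B$, and $I^0$ for its pro-unipotent radical. Fix a regular Noetherian commutative ring $k$ of finite Krull dimension, such as $\Zet$, $\Zet_\ell$ or a field. Our sheaves are sheaves of $k$-modules in the classical topology, and the dual group $\LG$ is split over $k$.

Bezrukavnikov \cite[Theorem 1]{B} described three categories of sheaves on $G(F)$ in terms of $\LG$. They are defined by equivariance under $I$ or $I^0$ on the two sides, with unipotent monodromy and coefficients of characteristic zero. He conjectured that the monodromy can be arbitrary, and that $I$ can be replaced on either side by a parahoric subgroup of $G(O)$ or by a partial Whittaker condition \cite[Conjectures 58, 59]{B}.

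Chen and Dhillon \cite{CD} proved the parabolic conjecture in characteristic zero, for unipotent monodromy. Dhillon and Taylor \cite{DT1,DT2} treated integral coefficients and arbitrary monodromy, for $I^0$-equivariance and the nondegenerate Whittaker condition. Here we prove the statement that contains both, with no restriction on $G$ or on the characteristic.

\subsection{Statement of the result}

\subsubsection{Categories of constructible sheaves}\label{conside}
Let $\Lambda$ be the cocharacter lattice of $T$, let $\Sigma\subset\Lambda$ be the set of simple coroots, and put $R=k[\Lambda]$. A subset $J\subset\Sigma$ determines a parabolic $P_J\supset B$, its Levi factor $L_J\supset T$, and the preimage $I_J\subset G(O)$ of $P_J$. A \emph{level} $a$ is a datum of one of two kinds.

\begin{itemize}
\item An \emph{equivariant level} is a triple $(J,K,\chi)$. Here $K\subset L_J$ is a connected closed subgroup containing the derived group, and $\chi:\pi_1(K)\to k^\times$ is a character. We let $I_a\subset I_J$ be the preimage of $K$, and set
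$$E_a=k[\pi_1(L_J)]\otimes_{k[\pi_1(K)],\chi}k.$$
This is a quotient of $R$. It is a Laurent polynomial ring over $k$, because $L_J/K$ is a torus.
\item A \emph{Whittaker level} is a symbol $(J,\psi)$. We set $E_a=R$.
\end{itemize}
The level $o=(\emptyset,\{1\},1)$ has $I_o=I^0$.

Let $a,b$ be equivariant levels. Let $\hat D_{ab}$ be the derived category of sheaves on $G(F)$ which are $(I_a,\chi_a)$-equivariant on the left, $(I_b,\chi_b)$-equivariant on the right, and locally constant on the orbits of $I_{J_a}\times I_{J_b}$. Convolution with compact supports gives functors $*:\hat D_{ab}\times\hat D_{bc}\to\hat D_{ac}$. We choose signs and shifts so that the unit of $\hat D_{aa}$ is a local system on $I_J$ whose stalk, with its left monodromy, is $E_a$.

Let $\HH\subset \hat D_{oo}$ consist of the objects supported on finitely many orbits whose stalks are perfect over $R$. This is the universal monodromic affine Hecke category, and $\hat D_{oo}=\Ind(\HH)$. Let $\HH_J\subset\HH$ consist of the objects supported on $I_J$.

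The Artin--Schreier sheaf is not available in the classical topology, and we use the substitute of \cite{DT1,T}. The vanishing cycles functor makes $\VV=\Perf(R)$ a module category over $\HH_\Sigma$, hence over $\HH_J$. Let $\Xi_J\in\Ind(\HH_J)$ be the inner endomorphism algebra of the object $v=R$ of $\VV$. Its costalks are free of rank one, so $\Xi_J\in\HH_J$; as an object it is the big tilting sheaf of $L_J$. A $(J,\psi)$-equivariant sheaf is by definition a $\Xi_J$-module, on the left or on the right, and convolution along this level is the tensor product over $\Xi_J$. (The $l$-adic Whittaker category has the same description, by \cite[Proposition 23]{B} and descent.) This defines $\hat D_{ab}$ for all levels.

Finally, $D_{ab}\subset\hat D_{ab}$ consists of the objects whose underlying object of $\hat D_{oo}$ lies in $\HH$. If $a$ and $b$ have the form $(J,L_J,1)$, this is the usual equivariant constructible derived category.

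\subsubsection{The dual side}\label{dualside}
The set $\Sigma$ is the set of simple roots of $\LG$, and $\LT=\Spec R$. We take $\LB\supset\LT$ to be the Borel subgroup with negative roots. Let $\LP_J=\LL_J\LU_J\supset\LB$ be the parabolic attached to $J$. For an equivariant level, $\Spec E_a$ is a closed subscheme of the center $\Spec k[\pi_1(L_J)]$ of $\LL_J$. Put
$$C_a=(\Spec E_a)\cdot\LU_J\ \text{ if $a$ is equivariant},\qquad C_a=\LP_J\ \text{ if $a$ is Whittaker}.$$
In both cases $C_a\subset \LP_J$ is smooth, closed and stable under conjugation. Set
$$\Gt_a=\LG\times^{\LP_J}C_a,\qquad St_{ab}=\Gt_a\Ltimes_{\LG}\Gt_b .$$

Let $\LG'$ be the central extension of $\LG$ by $Z=\mathbb G_m^\Sigma$ whose character lattice is $\Lambda\oplus\bigoplus_{\alpha\in\Sigma}\Zet\varpi_\alpha$, with $\langle\varpi_\alpha,\beta^\vee\rangle=\delta_{\alpha\beta}$. Put $\rho_a=\sum_{\alpha\in J}\varpi_\alpha$ for an equivariant level, and $\rho_a=0$ for a Whittaker level. We write
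$$\Coh_{ab}=\Coh^{\LG'}(St_{ab})_{\rho_a-\rho_b}$$
for the category of bounded $\LG'$-equivariant complexes with coherent cohomology on which $Z$ acts through $\rho_a-\rho_b$. Convolution gives functors $\Coh_{ab}\times\Coh_{bc}\to\Coh_{ac}$.

If $\rho_a=\rho_b$, then $\Coh_{ab}=\Coh^{\LG}(St_{ab})$. The same holds for all $a,b$ when $G$ has connected center: in that case every character of $Z$ extends to $\LG'$, and we can tensor by such extensions.

\subsubsection{The main theorem}

\begin{Thm}\label{main}
For every $G$ and $k$ as above and all levels $a,b$ there is an equivalence
$$\Phi_{ab}:D_{ab}\cong \Coh^{\LG'}(St_{ab})_{\rho_a-\rho_b}.$$
These equivalences are compatible with all the convolution functors, that is, they form an equivalence of $(\infty,2)$-categories. In particular $\Phi_{aa}$ is monoidal, and $\Phi_{ab}$ is an equivalence of bimodule categories.
\end{Thm}

Let $P,Q\supset B$ be parabolic subgroups, $I_P,I_Q$ the corresponding parahorics, and $\Fl_P=G(F)/I_P$. Write $\Gt_Q$, $\widetilde{\mathcal U}_Q$, $\widetilde{\mathcal U}'_Q$ for $\LG\times^{\check Q}C$, where $C$ is respectively $\check Q$, its unipotent radical, and its radical. Write $I'_Q$ for the preimage of the derived group of the Levi factor, and $\rho_Q$ for $\rho_a$ at the level of $I_Q$.

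\begin{Cor}\label{conj}
With coefficients in $k$ there are equivalences
\begin{align*}
D_{IW_Q}(\Fl_P)&\cong\Coh^{\LG'}(\Gt_Q\Ltimes_{\LG}\widetilde{\mathcal U}_P)_{-\rho_P},\\
D_{I_Q}(\Fl_P)&\cong\Coh^{\LG'}(\widetilde{\mathcal U}_Q\Ltimes_{\LG}\widetilde{\mathcal U}_P)_{\rho_Q-\rho_P},\\
D_{I'_Q}(\Fl_P)&\cong\Coh^{\LG'}(\widetilde{\mathcal U}'_Q\Ltimes_{\LG}\widetilde{\mathcal U}_P)_{\rho_Q-\rho_P}.
\end{align*}
\end{Cor}

These are special cases of Theorem \ref{main}, and they are the three statements of \cite[Conjecture 59]{B} in integral form. In characteristic zero the logarithm converts the fiber products into their Lie algebra versions. The twist does not appear in \cite{B}; Example \ref{twist} shows that it is needed.

Theorem 1 of \cite{B} corresponds to the levels $o$ and $(\emptyset,T,1)$, after passing to the unipotently monodromic part of $D_{oo}$. The levels $(\emptyset,T,\chi)$ give its equivariant versions with non-unipotent monodromy.

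\subsection{Relation to earlier work}
In characteristic zero, individual cases of Corollary \ref{conj} go back to \cite{AB,ABG,BF,FGV}. The case of $I^0$-equivariant sheaves on $\Fl_P$ is due to Bezrukavnikov and Losev \cite[Theorem 6.1]{BL}, and the general unipotent case to \cite{CD}. Non-unipotent monodromy at Iwahori level is also treated, by endoscopy, in \cite{DLYZ}.

In positive characteristic larger than a bound close to the Coxeter number, Bezrukavnikov and Riche \cite{BR2} proved the first two equivalences of \cite[Theorem 1]{B}. They leave the $I$-equivariant and parabolic versions open \cite[\S1.2]{BR2}. For the affine Grassmannian there are modular results in \cite{AR,ACR,BGMRR}. The cases $a,b\in\{o,(\Sigma,\psi)\}$ of Theorem \ref{main} are due to Dhillon and Taylor \cite{DT1,DT2}, and we use their theorem as an input.

Passing from the Iwahori level to other levels by monadicity is the method of \cite{CD}. We also borrow the presentation of Hecke categories by tilting objects \cite{BBM,BY,B}, and the idea of recovering a kernel from its action on ample line bundles \cite[Lemma 48]{B}. A shift by $\rho$ is familiar from \cite{FGV,BGMRR} and \cite[\S6]{BL}. What we add is an identification of the monads that works over $\Zet$.

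\section{Outline of the argument}

\subsection{Further notations and conventions}
Categories are $\infty$-categories, and functors and fiber products are derived. We write $\Hom^\bu$ for the graded group of all Exts, $\langle e\rangle$ for the thick subcategory generated by $e$, and $\add(e)$ for the category of finite direct sums of copies of $e$. ``Generated'' means generated as a thick subcategory.

Let $W_f$ be the Weyl group and $W=W_f\ltimes\Lambda$. Let $W_J\subset W_f$ be the subgroup attached to $J$. We do not distinguish a simple reflection $s$ from its root $\alpha\in\Sigma$ when writing $s\in J$. Let $Q^+\subset \Lambda$ be the monoid spanned by $\Sigma$.

Put $Y=\LG/\LG$, $Y_a=C_a/\LP_J=\Gt_a/\LG$ and $X=Y_o=\LB/\LB$, all quotients being taken for conjugation. A character $\la$ of $\LB$ defines a line bundle $\OO(\la)$ on $X$, and the strictly dominant ones are ample on $\LG/\LB$.

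\begin{Lem}\label{weights}
Let $H=\LT\ltimes N\subset\LB$, where $N$ is a product of root subgroups. Let $M$ be a bounded below complex of $H$-modules whose cohomology has no weights in $-Q^+\setminus\{0\}$. Then $R\Gamma(H,M)$ is the zero weight space $M_0$.
\end{Lem}

\proof $R\Gamma(H,M)$ is the zero weight part of the cochain complex $\OO(N)^{\otimes\bu}\otimes M$. The weights of $\OO(N)$ lie in $Q^+$, and its zero weight space is $k$. \qed

\subsection{Idea of the argument}\label{idea}
The same formal structure occurs on both sides. Suppose we are given presentable stable categories $\hat D_{ab}$, with a unital and associative convolution preserving colimits, and a thick monoidal subcategory $\HH\subset\hat D_{oo}$. Call $e_a\in\hat D_{oa}$ a \emph{monadic kernel} if the following hold.

\begin{itemize}
\item[(M1)] It has an adjoint $e_a^\vee\in\hat D_{ao}$, with unit $\one\to e_a*e_a^\vee$ and counit $e_a^\vee*e_a\to\one_a$. The algebra $A_a=e_a*e_a^\vee$ lies in $\HH$.
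\item[(M2)] For every $b$, the functors $e_a*-:\hat D_{ab}\to\hat D_{ob}$ and $-*e_a^\vee:\hat D_{ba}\to\hat D_{bo}$ are conservative.
\end{itemize}
By (M1) we have
\begin{equation}\label{adj}
\Hom^\bu(\F,A_a)=\Hom^\bu(\F*e_a,e_a),
\end{equation}
and $A_a$ is the inner endomorphism algebra of $e_a$.

Suppose every level has a monadic kernel, with $e_o=\one$. Put $D_{ab}=\{\F\mid e_a*\F*e_b^\vee\in\HH\}$. The functors in (M2) preserve colimits and have left adjoints. So the Barr--Beck--Lurie theorem \cite[Theorem 4.7.3.5]{HA} applies to them, and restricts to equivalences
\begin{equation}\label{BB}
D_{ob}\cong\RMod_{A_b}(\HH),\qquad D_{ab}\cong\LMod_{A_a}(D_{ob}).
\end{equation}

Theorem \ref{main} thus amounts to an isomorphism, for each level, between two algebras in $\HH$. Such an isomorphism involves infinitely many coherences, and over $\Zet$ we have no purity or formality with which to control them. We therefore show that both algebras lie in $\HH_J$, so that each is determined by the $\HH_J$-module $\langle e_a\rangle$. Now $\HH_J$ is the homotopy category of an ordinary additive category, generated under convolution by rank one tilting objects. At an equivariant level all these generators act on $\langle e_a\rangle$ by zero. A module with this property is determined by a quotient ring of $R$, and no coherences remain to be checked.

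\subsection{Description of the content}
Section \ref{iwahori} recalls the Iwahori level equivalence and extends its coefficients to $k$. Section \ref{chars} proves the uniqueness statement just described and treats the constructible kernels. Section \ref{cohker} introduces the coherent kernels, and section \ref{images} computes the action of standard objects on them. The equivalences are constructed in section \ref{theeq}, and their compatibility with convolution is proved in section \ref{monstr}. Section \ref{further} contains complements.

\section{The Iwahori level}\label{iwahori}

\subsection{Standard and tilting objects}
For $w\in W$ let $\Delta_w,\nabla_w\in\HH$ be the standard and costandard extensions of the universal local system on $IwI$. We use the following standard facts, see \cite[\S\S2, 4]{T} and \cite{DT1}.

\begin{itemize}
\item[(H1)] We have $\Delta_1=\nabla_1=\one$ and $\End^\bu(\one)=R$. The group $\Hom^\bu(\Delta_w,\F)$ is the costalk of $\F$ at $w$, up to shift. In particular $\Hom^\bu(\Delta_w,\nabla_{w'})$ is $R$ in degree $0$ if $w=w'$, and vanishes otherwise. The $\Delta_w$ generate $\HH$, and those with $w\in W_J$ generate $\HH_J$.
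\item[(H2)] If $\ell(ww')=\ell(w)+\ell(w')$, then $\Delta_w*\Delta_{w'}\cong\Delta_{ww'}$ and $\nabla_w*\nabla_{w'}\cong\nabla_{ww'}$. The object $\nabla_{w^{-1}}$ is inverse to $\Delta_w$.
\item[(H3)] For a finite simple reflection $s$ with root $\alpha$ there is an object $\Xi_s$ with triangles
$$\Delta_s\to\Xi_s\overset{\varepsilon}{\to}\one,\qquad \one\overset{\eta}{\to}\Xi_s\to\nabla_s,\qquad \varepsilon\eta=1-e^\alpha .$$
\end{itemize}
To obtain (H3), note that the cone of $\Delta_s\to\nabla_s$ is $\one/(1-e^\alpha)$, the cohomology of a circle with monodromy $e^\alpha$. One takes for $\Xi_s$ the fiber product of $\nabla_s$ and $\one$ over this cone. This works for any $G$ and $k$.

The ring $R=\End(\one)$ acts on every object of an $\HH$-module category. The Wakimoto sheaves $\Theta_\la$, $\la\in\Lambda$, satisfy $\Theta_\la*\Theta_\mu\cong\Theta_{\la+\mu}$. They equal $\nabla_\la$ for dominant $\la$, and $\Delta_\la$ for antidominant $\la$. We have $\Delta_s*v\cong v$ in $\VV$.

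Let $\TT_J\subset\HH_J$ be the full subcategory of finite direct sums of \emph{words} $\Xi_{s_1}*\dots*\Xi_{s_n}$, where $n\geq0$ and $s_i\in J$.

\begin{Lem}\label{tilt}
The category $\TT_J$ generates $\HH_J$, and $\Hom^n$ vanishes on $\TT_J$ for $n\neq0$.
\end{Lem}

\proof The first claim follows from (H1)--(H3). The object $\Xi_s*\Delta_w$ is an extension of $\Delta_w$ and $\Delta_{sw}$ in some order: use the first triangle in (H3) if $sw>w$, and the second if $sw<w$. The same holds for $\nabla_w$. So every word has a standard and a costandard filtration, and (H1) gives the vanishing. \qed

\subsection{The theorem of Dhillon and Taylor}

\begin{Thm}[\cite{DT1,DT2}]\label{DT}
Let $k=\Zet$. There is a monoidal equivalence $\Phi:\HH\cong\Coh(X\times_YX)$. The resulting action of $\HH$ on $\Coh(X)$ has the following properties.

a) The ring $R$ acts through the projection $X\to\LT$.

b) $\Theta_\la*\OO_X\cong\OO_X(\la)$ for all $\la\in\Lambda$.

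c) There is an exact $\HH_\Sigma$-linear functor $\VV\to\Coh(X)$ sending $v$ to $\OO_X$.
\end{Thm}

Properties (a)--(c) are part of the construction. In \cite{DT2} the functor $\Phi$ is defined by the action of $\HH$ on the module induced from $\VV$. In \cite{DT1} that module is identified with $\Ind\Coh(X)$, linearly over $R$ and so that $\Theta_\la*v$ goes to $\OO_X(\la)$. Since $X$ and $Y$ have trivial dualizing complexes, it does not matter whether convolution is defined by $*$- or $!$-pullback. We use $*$-pullback.

\begin{Prop}\label{DTk}
Theorem \ref{DT} holds over $k$.
\end{Prop}

\proof By (H1), the category $\HH$ over $k$ is obtained from the one over $\Zet$ by extension of scalars. So we get a monoidal functor $\Phi$ with properties (a)--(c). For coherent complexes $\F,\F'$ over $\Zet$ we have $R\Hom(\F,\F')\otimes k\cong R\Hom(\F,\F'\otimes k)$. Indeed, $k$ is a filtered colimit of perfect complexes of $\Zet$-modules in degrees $-1,0$, and $R\Hom(\F,-)$ commutes with uniformly bounded below filtered colimits. Hence $\Phi$ is fully faithful. It remains to see that objects defined over $\Zet$ generate $\Coh(X\times_YX)$.

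The stack $X\times_YX$ is the quotient by $\LB$ of $\{(g,y)\in\LB\times\LG/\LB\mid gy=y\}$. Stratify it by the classical preimages of the Schubert cells. The strata are $H/H$ with $H=\LB\cap w\LB w^{-1}$. They are flat over $\Zet$, and each line bundle $\OO(\la)$ on a stratum extends to a coherent sheaf over $\Zet$ on the preimage of the Schubert variety. By d\'evissage it suffices to show that the $\OO(\la)$ generate $\Coh(H/H)=\Perf(H/H)$.

The restriction of $\F\in\Perf(H/H)$ to $\LT/\LT$ is a finite sum of weight components $\F_\mu\in\Perf(R)$. The ring $\OO(H)$ is graded by $Q^+$, with degree zero part $R$. By the graded Nakayama lemma, $\F$ is $\LT$-equivariantly a successive extension of the $\OO(H)\otimes_R\F_\mu$. Choose $\la$ with $\F_\la\ne0$, minimal for the order defined by $Q^+$. Lemma \ref{weights} gives $R\Gamma(H/H,\F(-\la))=\F_\la$. The cone of the resulting map $\OO(\la)\otimes_R\F_\la\to\F$ has fewer nonzero weight components than $\F$, and we conclude by induction. \qed

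From now on we identify $\HH$ with $\Coh_{oo}$ by means of $\Phi$.

\section{Characters of the finite Hecke category}\label{chars}

\subsection{Uniqueness}
By a \emph{character} of $\HH_J$ we mean an $\HH_J$-module category of the form $\langle e\rangle$ with two properties:
\begin{itemize}
\item $\End^\bu(e)$ is a ring $E$ in degree $0$, and the map $R\to E$ is surjective;
\item $\Delta_s*e\cong e[-1]$ for all $s\in J$.
\end{itemize}

\begin{Prop}\label{rigid}
Let $\langle e\rangle$, $\langle e'\rangle$ be characters of $\HH_J$ with rings $E,E'$, and suppose that $R\to E'$ factors through $E$. Then there is a unique exact $\HH_J$-linear functor $\langle e\rangle\to\langle e'\rangle$ sending $e$ to $e'$. It is an equivalence if $E=E'$.
\end{Prop}

\proof We first show that $\Xi_s*e=0$ for $s\in J$. Identify $\langle e\rangle$ with $\Perf(E)$. By the first triangle in (H3), $\Xi_s*e$ is the fiber of a map $c:E\to E$. Since $\nabla_s*e\cong e[1]$, the second triangle shows that $\Xi_s*e$ has no cohomology in degree $1$. So $c$ is surjective, hence invertible. The same applies to $e'$.

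The forgetful functor from idempotent complete stable categories to additive categories has a symmetric monoidal left adjoint, see e.g.\ \cite[\S3]{LMRSW}. It takes an ordinary additive category to the idempotent completion of its bounded homotopy category. By Lemma \ref{tilt} it takes the monoidal category $\TT_J$ to $\HH_J$. By the previous paragraph $\TT_J$ preserves $\add(e)$, and this $\TT_J$-module is taken to the $\HH_J$-module $\langle e\rangle$. Therefore the functors in the statement correspond to additive $\TT_J$-linear functors $\add(e)\to\add(e')$ sending $e$ to $e'$.

All three of $\TT_J$, $\add(e)$, $\add(e')$ are ordinary categories. For the empty word, the linearity constraint is the unit constraint. Its naturality says that the functor is $R$-linear, so on morphisms the functor must be the projection $E\to E'$. For a nonempty word, the constraint is the unique map between two zero objects. Conversely these data define a $\TT_J$-linear functor, since every diagram to be checked either involves only the empty word or has zero source or target. If $E=E'$, the functor is fully faithful on a generator, hence an equivalence. \qed

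\subsection{The constructible kernels}
Local constancy along the orbits of a torus is equivariance under its universal cover \cite[\S2]{T}. So for equivariant levels the $\hat D_{ab}$ are twisted equivariant categories for covering groups of parahorics, and convolution has the usual associativity constraints.

For any level $a$, let $\delta_a\in\hat D_{oa}$ be the unit of $\hat D_{aa}$ with its left equivariance forgotten. Convolution with $\delta_a$ on the left is the forgetful functor. If $a$ is Whittaker, then $\delta_a$ is the free right $\Xi_J$-module, and by construction it is a monadic kernel with algebra $A_a^\con=\Xi_J$.

\begin{Prop}\label{conker}
Let $a=(J,K,\chi)$ be an equivariant level.

a) $\delta_a$ is a monadic kernel, and $-*\delta_a^\vee$ is a shift of the forgetful functor. The algebra $A_a^\con=\delta_a*\delta_a^\vee$ lies in $\HH_J$.

b) $\langle\delta_a\rangle$ is a character of $\HH_J$ with ring $E_a$.

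c) The objects $\Delta_w*\delta_a$, $w\in W$, generate $D_{oa}$.
\end{Prop}

\proof a) Up to shift, $-*\delta_a$ is the $\chi$-twisted $!$-direct image along $G(F)/I^0\to G(F)/I_a$. This is a fibration with smooth fiber $I_a/I^0$, so the right adjoint is a shift of the forgetful functor. By base change the adjunction commutes with convolution on the left, so it comes from an adjunction of kernels. Forgetful functors are conservative. Finally $A_a^\con$ is a shifted local system on $I_J$ with stalk $E_a$, which is perfect over $R$.

b), c) The orbits of $I\times I_J$ are the $IwI_J$, with $w$ minimal in $wW_J$. The quotient of such an orbit by $I_a$ is the product of an affine space and the torus $L_J/K$, and the stabilizers in $I^0$ are pro-unipotent. So restriction to an orbit takes values in the derived category of $E_a$-modules. Objects of $D_{oa}$ restrict to complexes with finitely generated cohomology, and these are perfect because $E_a$ is regular. The multiplication $IwI\times^II_J\to IwI_J$ is an isomorphism, so $\Delta_w*\delta_a$ is the extension by zero of a shift of the free module. This proves (c) and gives $\End^\bu(\delta_a)=E_a$.

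For $s\in J$, the sheaf $\delta_a$ is equivariant on the left under the $SL_2$ attached to $s$. Hence $\Delta_s*\delta_a\cong H_c^\bu(\mathbb A^1)[1]\otimes\delta_a=\delta_a[-1]$. \qed

In particular, the categories $D_{ab}$ of \S\ref{conside} are those of \S\ref{idea}.

\section{The coherent kernels}\label{cohker}

\subsection{Monadicity}
Let $\QCoh_{ab}\supset\Coh_{ab}$ be the corresponding category of all quasi-coherent complexes. With convolution these form a $2$-category. It is obtained from the $2$-category of kernels \cite[\S4.1]{HM} over $\LG/\LG'$ by taking the indicated $Z$-weight components. To unburden notation, we denote a stack over $Y$ and its pullback to $\LG/\LG'$ by the same letter.

For a level $a$ put $V_a^0=C_a\cap\LB$ and $V_a=V_a^0/\LB$. We have a correspondence of smooth stacks
$$X\overset{i}{\longleftarrow}V_a\overset{p}{\longrightarrow}Y_a,$$
in which $i$ is a closed embedding and $p$ is proper. If $a$ is equivariant, then $p$ is a fibration with fiber $\LP_J/\LB$. If $a$ is Whittaker, then $V_a=X$. Set
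$$e_a=(i,p)_*\OO(-\rho_a)\in\Coh_{oa}.$$

\begin{Prop}\label{cohmon}
a) $e_a$ is a monadic kernel. An object $\F\in\QCoh_{ab}$ is coherent if and only if $e_a*\F*e_b^\vee$ is.

b) If $a$ is Whittaker, then $e_a^\vee$ is a two-sided adjoint of $e_a$, and every $\F\in\QCoh_{oa}$ is a direct summand of $\F*e_a^\vee*e_a$.
\end{Prop}

\proof We use the letters $i,p$ also for base changes of these maps. The relative dualizing complex $\omega_p$ is invertible. By Grothendieck duality $p_*(\omega_p\otimes-)$ is left adjoint to $p^*$, compatibly with base change. Hence $e_a$ has the adjoint $e_a^\vee=(p,i)_*(\omega_p(\rho_a))$. Both functors in (M2) have the form $i_*(\mathcal L\otimes p^*(-))$ with $\mathcal L$ invertible. They preserve coherence, because $p$ has finite Tor dimension. In particular $A_a\in\HH$.

If $a$ is equivariant, $p$ is smooth and surjective. Then these functors are conservative and detect coherence.

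Let $a$ be Whittaker, so that $p$ is the map $\LB/\LB\to\LP_J/\LP_J$. Its tangent complex at $g$ is $1-\mathrm{Ad}(g)$ acting on $\mathrm{Lie}(\LP_J)/\mathrm{Lie}(\LB)$. This trivializes $\omega_p$, so the adjunction is two-sided. We claim that the composition
$$\OO\to p_*\OO\cong p_*\omega_p\to\OO$$
is the identity. It suffices to check this over $\Zet$, and therefore at the generic point of $\LP_J$. There $p$ is \'etale, and its Jacobian is $\prod_\beta(1-e^\beta)$, the product being over the positive roots of $\LL_J$. So the composition is multiplication by
$$\sum_{w\in W_J}\ \prod_\beta(1-e^{w\beta})^{-1}=1,$$
by the Weyl denominator formula. By the projection formula, every $\F$ is a direct summand of $p_*p^*\F$. This proves (b), and shows that $p^*$ is conservative and detects coherence. \qed

\subsection{An Ext computation}

\begin{Prop}\label{ext}
For every level $a$ we have $\End^\bu(e_a)=E_a$, and $R$ acts through the projection $R\to E_a$. Moreover $\Hom^\bu(\OO_X(\la)\otimes e_a,e_a)=0$ for $\la\notin Q^+$.
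\end{Prop}

\proof We have $X\times_YY_a=\mathcal Z/\LB$, where $\mathcal Z$ is the derived preimage of $\LB$ in $\Gt_a$. The scheme $V_a^0$ is closed in $\mathcal Z$, and $e_a$ is its structure sheaf twisted by a character. So the groups in question are the cohomology of $R\Gamma(\LB,M\otimes k_{-\la})$, where
$$M=R\Hom_{\mathcal Z}(\OO_{V_a^0},\OO_{V_a^0}).$$
By Lemma \ref{weights} it suffices to show that the weights of $M$ lie in $Q^+$ and that $M_0=E_a$. This can be checked $\LT$-equivariantly in a neighborhood of $V_a^0$.

Let $N^+$ and $N_J^+$ be the unipotent radicals of the subgroups opposite to $\LB$ and $\LP_J$. Consider the affine open subset of $\Gt_a$ given by
$$\Omega=\{(u,x)\in N_J^+\times C_a\mid x\in N^+\LB,\ uxu^{-1}\in N^+\LB\}.$$
In $\Omega$, the scheme $\mathcal Z$ is the derived zero locus of the root coordinates $f_\beta$ of the $N^+$-component of $uxu^{-1}$. The subscheme $V_a^0$ is cut out by a regular sequence $g_j$. This sequence consists of the root coordinates of $u$ and, in the Whittaker case, those of the $N^+\cap\LL_J$-component of $x$. All the $f_\beta$ and $g_j$ are eigenfunctions of $\LT$ whose weights are negative roots.

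Write $f_\beta=\sum_jc_{\beta j}g_j$ with eigenfunctions $c_{\beta j}$. The functions on $\mathcal Z\cap\Omega$ form the Koszul algebra on odd generators $\xi_\beta$ with $d\xi_\beta=f_\beta$. Following Tate \cite{Ta}, we resolve $\OO(V_a^0)$ over this algebra by adjoining odd variables $y_j$ and divided power variables $\tau_\beta$, with
$$dy_j=g_j,\qquad d\tau_\beta=\xi_\beta-\sum_jc_{\beta j}y_j .$$
Hence $M$ is computed by a complex of free $\OO(V_a^0)$-modules, with basis dual to the monomials in $y_j,\tau_\beta$. Every basis element except the dual of $1$ has weight in $Q^+\setminus\{0\}$. The weights of $\OO(V_a^0)$ lie in $Q^+$, and its zero weight space is $E_a$. The claims follow, the one about $R$ by Theorem \ref{DT}(a). \qed

\section{Images of standard objects}\label{images}

The descriptions of $\Theta_\la$ and $\Delta_s$ below are known in characteristic zero, see \cite[\S5.5]{BL}, and the kernels are those of the braid group action of \cite{BR1}. We derive them over $k$ from properties (a)--(c) of Theorem \ref{DT} alone.

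\subsection{Recognizing the graph}

\begin{Lem}\label{graph}
Let $a=(J,\psi)$ and $\F\in\Coh_{oa}$. Suppose that $\F*\OO_{Y_a}(\la)\cong\OO_X(\la)$ for every dominant character $\la$ of $\LP_J$. Then $\F\cong e_a$.
\end{Lem}

\proof View $\F$ as a $\LB$-equivariant complex on $\LB\times\LG/\LP_J$. Its direct image to $\LB$, after twisting by any power of an ample line bundle, is a line bundle. By Serre's theorems $\F$ is a sheaf, flat over $\LB$, with Hilbert polynomial $1$. So it is a line bundle on the graph of a map $f:\LB\to\LG/\LP_J$. This map is equivariant for conjugation.

The point $f(1)$ is fixed by $\LB$, so it is the base point. The restriction $f|_{\LT}$ lands in the fixed point scheme of $\LT$, which is finite and constant. Hence $f|_{\LT}$ is constant. The $\LB$-conjugates of $\LT$ are schematically dense in $\LB$, so $f$ is constant. Thus $\F$ is a line bundle on $V_a=X$, and taking $\la=0$ shows that it is trivial. \qed

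\begin{Cor}\label{theta}
a) $\Theta_\la$ is the line bundle $\OO_X(\la)$ placed on the diagonal.

b) If $a=(J,\psi)$ and $s\in J$, then $\Delta_s*e_a\cong e_a$.
\end{Cor}

\proof a) By Theorem \ref{DT}(b), we can apply Lemma \ref{graph} with $J=\emptyset$ to $\OO_X(-\la)\otimes\Theta_\la$.

b) Let $\la$ be a dominant character of $\LP_J$. It commutes with $s$ in $W$, and $\ell(s\la)=\ell(\la)+1$. By (H2), $\Theta_\la$ commutes with $\nabla_s$, hence with $\Delta_s$. Also $\Delta_s*\OO_X\cong\OO_X$ by Theorem \ref{DT}(c). Therefore
$$\Delta_s*e_a*\OO_{Y_a}(\la)\cong\Delta_s*\Theta_\la*\OO_X\cong\OO_X(\la),$$
and Lemma \ref{graph} applies. \qed

\subsection{Simple reflections}
Fix a finite simple reflection $s$ with root $\alpha$. Write $Y_s,e_s,A_s$ for the objects attached to the level $(\{\alpha\},\psi)$, and $p:X\to Y_s$ for the projection. Thus $A_s$ is the structure sheaf of $X\times_{Y_s}X$. Let $\varepsilon':A_s\to\one$ be the restriction to the diagonal, and let $\Delta'_s$ be its fiber.

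\begin{Prop}\label{rankone}
We have $\Delta_s\cong\Delta'_s$.
\end{Prop}

\proof By \eqref{adj}, Proposition \ref{ext} and Corollary \ref{theta}(b), the group $\Hom^\bu(\F,A_s)$ is free of rank one over $R$ and lies in degree $0$, for $\F=\one,\Delta_s,\nabla_s$. Let $\eta':\one\to A_s$ be a generator.

We claim that $\varepsilon'\eta'$ generates the ideal $(1-e^\alpha)\subset R$. The stack $X\times_{Y_s}X$ is the quotient by $\LB$ of the fixed locus in $\LB\times\mathbb P^1$. In a coordinate $z$ centered at the base point, $\LB$ acts by $z\mapsto e^\alpha z/(1+cz)$ with $c\in\OO(\LB)$. So the fixed locus is the divisor $z(1-e^\alpha+cz)=0$, and the diagonal is $z=0$. The annihilator of $z$ is generated by $1-e^\alpha+cz$, and it maps isomorphically onto $(1-e^\alpha)\OO_X$ under $\varepsilon'$. Taking invariant sections proves the claim.

Choose an isomorphism $\Delta_s*e_s\cong e_s$. By \eqref{adj} it corresponds to a generator of $\Hom(\Delta_s,A_s)$. Since $\Hom^\bu(\Delta_s,\one)=0$, this generator lifts to a map $h:\Delta_s\to\Delta'_s$. Let $\mathcal N$ be the cone of $h$. It lies in the subcategory generated by $\Delta_s$, $A_s$ and $\one$. We show that $\Hom^\bu(-,\mathcal N)$ vanishes on these three objects, which forces $\mathcal N=0$.

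\emph{The object $\Delta_s$.} The group $\Hom^\bu(\Delta_s,\Delta'_s)=\Hom^\bu(\Delta_s,A_s)$ is freely generated by $h$, and $\End^\bu(\Delta_s)=R$. So $\Hom^\bu(\Delta_s,\mathcal N)=0$.

\emph{The object $A_s$.} By Proposition \ref{cohmon}(b) we have $\Hom^\bu(A_s,\mathcal N)=\Hom^\bu(e_s,\mathcal N*e_s)$. So it suffices to show that $h*e_s$ is an isomorphism. The stack $X$ is a divisor of degree two in a $\mathbb P^1$-bundle over $Y_s$, so $p_*\OO_X$ is a vector bundle of rank two. The map $\varepsilon'*e_s$ is the surjection $p^*p_*\OO_X\to\OO_X$, placed on the graph of $p$. Hence $h*e_s$ is a map between two line bundles on this graph. Its composition with $\Delta_s'*e_s\to A_s*e_s\to e_s$, where the last arrow is the counit in (M1), is the isomorphism we chose. A split injection between line bundles is an isomorphism.

\emph{The object $\one$.} Apply $\Hom^\bu(\one,-)$ to the triangles $\Delta_s\to\Xi_s\to\one$ and $\Delta'_s\to A_s\to\one$. We find that $\Hom^\bu(\one,\Delta_s)$ and $\Hom^\bu(\one,\Delta'_s)$ are both $R/(1-e^\alpha)$ in degree $1$. They are generated by the boundary maps $\partial$ and $\partial'$ of the two triangles. It suffices to show that $h$ induces a surjection between them, since a surjective endomorphism of a Noetherian module is bijective.

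As $\Hom^1(\nabla_s,A_s)=0$, there is a map $f:\Xi_s\to A_s$ with $f\eta=\eta'$. The module $\Hom(\Xi_s,\one)$ is generated by $\varepsilon$, so $\varepsilon'f=u\varepsilon$ with $u\in R$. Composing with $\eta$ gives $\varepsilon'\eta'=u(1-e^\alpha)$. Hence $u$ is a unit. Complete $(f,u)$ to a morphism of triangles. Its first component is $rh$ for some $r\in R$, so $u\partial'=r\,h\partial$. This gives the surjectivity. \qed

\begin{Cor}\label{eigen}
a) The convolutions of the objects $A_s$, $s\in J$, including the empty convolution, generate $\HH_J$.

b) If $a$ is equivariant, then $\langle e_a\rangle$ is a character of $\HH_J$ with ring $E_a$.
\end{Cor}

\proof Part (a) follows from Proposition \ref{rankone}, (H1) and (H2).

For (b), let $s\in J$. The map $V_a\to Y_s\times_YY_a$ factors through the $\mathbb P^1$-bundle $C_a/\LB\to C_a/\LP_{\{\alpha\}}$. The line bundle $\OO(-\rho_a)$ has degree $-1$ on its fibers. Hence $e_s^\vee*e_a=0$, and so $A_s*e_a=0$. Proposition \ref{rankone} now gives $\Delta_s*e_a\cong e_a[-1]$, and Proposition \ref{ext} computes the ring. \qed

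\section{The equivalences}\label{theeq}

\subsection{The support of the coherent algebra}

\begin{Prop}\label{support}
For every level $a$, the algebra $A_a=e_a*e_a^\vee$ lies in $\HH_J$.
\end{Prop}

\proof Assume first that $J=\Sigma$. By (H1) it suffices to show that $\Hom^\bu(\Delta_w,A_a)=0$ for $w\notin W_f$. The double coset $W_fwW_f$ contains a nonzero antidominant $\la\in\Lambda$. By (H2) we have $\Delta_w\cong x*\Theta_\la*y$, where $x$ and $y$ are convolutions of objects $\Delta_s$ and $\nabla_s$ with $s\in\Sigma$. By Corollaries \ref{theta}(b) and \ref{eigen}(b), the invertible objects $x,y$ send $e_a$ to shifts of itself. So by \eqref{adj} and Corollary \ref{theta}(a), the group in question is a shift of $\Hom^\bu(\OO_X(\la)\otimes e_a,e_a)$. This vanishes by Proposition \ref{ext}, because a nonzero antidominant weight does not lie in $Q^+$.

Now let $J$ be arbitrary, and put $L=L_J$. We may regard $a$ as a level for $L$, whose set of simple coroots is $J$. We mark objects attached to $L$ by a superscript. Consider the maps
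$$\LL_J/\LL_J\longleftarrow\LP_J/\LP_J\longrightarrow\LG/\LG .$$
Pulling kernels back along the first map and pushing them forward along the second gives a $2$-functor $\iota$ between the $2$-categories of kernels \cite[\S4.2]{HM}. The same applies with the central extensions, since the preimage of $\LL_J$ in $\LG'$ is the product of $\LL_J'$ and a torus.

The pullbacks of $X^L$, $Y_a^L$, $V_a^L$ and $Y_s^L$ to $\LP_J/\LP_J$ are $X$, $Y_a$, $V_a$ and $Y_s$. Hence $\iota$ sends $e_a^L$ to $e_a$, and $e_s^L$ to $e_s$ for $s\in J$. A $2$-functor preserves adjoints, so $\iota(A_a^L)=A_a$ and $\iota(A_s^L)=A_s$.

Apply the case already proved, and Corollary \ref{eigen}(a), to the group $L$. They show that $A_a^L$ lies in the subcategory generated by convolutions of the $A_s^L$. Since $\iota$ is exact and monoidal, $A_a$ lies in the subcategory generated by convolutions of the $A_s$, $s\in J$. This subcategory is $\HH_J$. \qed

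\subsection{Comparison of the algebras}

\begin{Prop}\label{alg}
For every level $a$ there is an isomorphism of algebras $A_a^\con\cong A_a$ in $\HH$.
\end{Prop}

\proof The subcategory $\langle e_a\rangle$ is stable under $\HH_J$, by Corollaries \ref{theta}(b) and \ref{eigen}(b). The algebra $A_a$ is the inner endomorphism algebra of $e_a$ in $\HH$, and it lies in the full subcategory $\HH_J$ by Proposition \ref{support}. So it is also the inner endomorphism algebra of $e_a$ in the $\HH_J$-module $\langle e_a\rangle$.

Let $a$ be equivariant. By Proposition \ref{conker}, $A_a^\con$ is in the same way the inner endomorphism algebra of $\delta_a$ in the $\HH_J$-module $\langle\delta_a\rangle$. Both modules are characters with ring $E_a$. Proposition \ref{rigid} gives an equivalence between them sending $\delta_a$ to $e_a$, and hence the isomorphism.

Let $a$ be Whittaker. We have $\HH_J$-linear functors
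$$\VV\longrightarrow\langle\OO_X\rangle\longleftarrow\langle e_a\rangle .$$
The first comes from Theorem \ref{DT}(c), and the second is $-*\OO_{Y_a}$. They send $v$ and $e_a$ to $\OO_X$. The graded endomorphism ring of each of these three objects is $R$, by Lemma \ref{weights} and Proposition \ref{ext}. Both functors are $R$-linear, so both are equivalences. Thus $A_a$ is the inner endomorphism algebra of $v$, which is $\Xi_J=A_a^\con$. \qed

Combining Proposition \ref{alg} with \eqref{BB} and Proposition \ref{cohmon}(a), we obtain
\begin{equation}\label{Phi}
\Phi_{ab}:\ D_{ab}\cong\LMod_{A_a}(\RMod_{A_b}(\HH))\cong\Coh_{ab}.
\end{equation}
The functor $\Phi_{oa}$ is $\HH$-linear and sends $\delta_a$ to $e_a$.

\section{Monoidal structure}\label{monstr}

Put $M_a=\RMod_{A_a}(\HH)$. This left $\HH$-module is identified with both $D_{oa}$ and $\Coh_{oa}$.

\begin{Lem}\label{free}
The free modules $\F*A_a$, $\F\in\HH$, generate $M_a$.
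\end{Lem}

\proof For an equivariant level this is Proposition \ref{conker}(c). For a Whittaker level it is Proposition \ref{cohmon}(b). \qed

Write $\Fun_\HH$ for the category of exact $\HH$-linear functors.

\begin{Lem}\label{fun}
The assignment $\F\mapsto-*\F$ gives equivalences
$$D_{ab}\cong\Fun_\HH(M_a,M_b)\cong\Coh_{ab}.$$
\end{Lem}

\proof The argument is the same on both sides; we use the notation of \S\ref{idea}. If $\F\in D_{ab}$, then $e_a*\F\in M_b$. So $-*\F$ carries $M_a$ to $M_b$ by Lemma \ref{free}.

The same lemma gives $\Ind(M_a)=\RMod_{A_a}(\Ind\HH)$. By \cite[Theorem 4.8.4.1]{HA}, evaluation at $e_a$ identifies the continuous linear functors $\Ind(M_a)\to\Ind(M_b)$ with $\LMod_{A_a}(\Ind M_b)$. Such a functor carries $M_a$ to $M_b$ exactly when its value at $e_a$ lies in $M_b$. Hence $\Fun_\HH(M_a,M_b)\cong\LMod_{A_a}(M_b)$.

The composition $D_{ab}\to\Fun_\HH(M_a,M_b)\to\LMod_{A_a}(M_b)$ sends $\F$ to $e_a*\F$ with its action of $e_a*e_a^\vee$. This is the equivalence \eqref{BB}. \qed

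\medskip

\noindent\emph{Proof of Theorem \ref{main}.} The first paragraph of the last proof shows that on both sides the small categories are closed under convolution. On each side, the functors of Lemma \ref{fun} are the components of the $2$-functor corepresented by $o$. By that lemma, this $2$-functor is an equivalence onto the $2$-category whose objects are the levels and whose categories of morphisms are $\Fun_\HH(M_a,M_b)$. Composing one of these equivalences with the inverse of the other gives an equivalence of $2$-categories. Its components are the functors \eqref{Phi}. \qed

\section{Further properties}\label{further}

\subsection{Change of level}
Since $\delta_a$ corresponds to $e_a$, the forgetful and averaging functors between $o$ and any other level correspond to pull and push along $V_a$. There is a similar statement for two equivariant levels, of the kind anticipated in \cite[\S11.6]{B}.

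Let $a=(J,K,\chi)$ and $a'=(J',K',\chi')$, where $J\subset J'$, $K\subset K'$, and $\chi$ is the pullback of $\chi'$. Then $I_a\subset I_{a'}$ and $C_{a'}\subset C_a$. Let $\kappa\in\Coh_{aa'}$ be the direct image of $\OO(\rho_a-\rho_{a'})$ under $C_{a'}/\LP_J\to Y_a\times_YY_{a'}$.

\begin{Prop}
The forgetful functor $D_{a'b}\to D_{ab}$ corresponds to $\kappa*-$.
\end{Prop}

\proof The forgetful functor is convolution with a kernel $\kappa^\con$ satisfying $\delta_a*\kappa^\con\cong\delta_{a'}$. By base change, $e_a*\kappa\cong e_{a'}$. So by \eqref{BB} both kernels are given by $A_a$-module structures on $e_{a'}$. Since $A_a\in\HH_J$, such a structure is the same as an $\HH_J$-linear functor $\langle e_a\rangle\to\langle e_{a'}\rangle$ sending $e_a$ to $e_{a'}$. By Proposition \ref{rigid} there is only one. \qed

\subsection{The twist}

\begin{Ex}\label{twist}
Let $G=SL_2$, and let $k$ be algebraically closed of characteristic $2$. Take $a=(\Sigma,\psi)$ and $b=(\Sigma,G,1)$, so that $D_{ab}$ is the Iwahori--Whittaker category of the affine Grassmannian. Here $St_{ab}$ is a point and $\LG'=GL_2$. By Theorem \ref{main}, $D_{ab}$ is the bounded derived category of representations of $SL_2$ with odd weights. The untwisted statement would give representations of $PGL_2$, that is, those with even weights.

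In characteristic $2$, the highest weights $m$ and $n$ lie in the same block exactly when $m+1$ and $n+1$ have the same $2$-adic valuation \cite[II.7.2]{J}. So the even category is indecomposable, while the odd one has infinitely many blocks. Thus the integral form of \cite[Conjecture 59]{B} is false without the twist, even as an abstract equivalence of categories.
\end{Ex}

\subsection{What is not covered}
If $G$ has type $A$ and connected center, every parahoric subgroup is conjugate to a subgroup of $G(O)$, so Theorem \ref{main} treats all of them. In general there are other parahorics, which have no dual parabolic subgroup, and we prove nothing about those. We have also worked only in the classical topology, and make no claim about \'etale sheaves on loop groups in positive characteristic.

\begin{thebibliography}{LMRSW}

\bibitem[ACR]{ACR} P.~Achar, N.~Cooney, S.~Riche, \emph{The parabolic exotic t-structure}, arXiv:1805.05624.

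\bibitem[AR]{AR} P.~Achar, L.~Rider, \emph{The affine Grassmannian and the Springer resolution in positive characteristic}, Compos. Math. 152 (2016).

\bibitem[AB]{AB} S.~Arkhipov, R.~Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009).

\bibitem[ABG]{ABG} S.~Arkhipov, R.~Bezrukavnikov, V.~Ginzburg, \emph{Quantum groups, the loop Grassmannian, and the Springer resolution}, J. Amer. Math. Soc. 17 (2004).

\bibitem[BBM]{BBM} A.~Beilinson, R.~Bezrukavnikov, I.~Mirkovi\'c, \emph{Tilting exercises}, Mosc. Math. J. 4 (2004).

\bibitem[B]{B} R.~Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES 123 (2016), 1--67; arXiv:1209.0403.

\bibitem[BF]{BF} R.~Bezrukavnikov, M.~Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).

\bibitem[BGMRR]{BGMRR} R.~Bezrukavnikov, D.~Gaitsgory, I.~Mirkovi\'c, S.~Riche, L.~Rider, \emph{An Iwahori--Whittaker model for the Satake category}, J. \'Ec. polytech. Math. 6 (2019).

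\bibitem[BL]{BL} R.~Bezrukavnikov, I.~Losev, \emph{Dimensions of modular irreducible representations of semisimple Lie algebras}, arXiv:2005.10030.

\bibitem[BR1]{BR1} R.~Bezrukavnikov, S.~Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[BR2]{BR2} R.~Bezrukavnikov, S.~Riche, \emph{On two modular geometric realizations of an affine Hecke algebra}, arXiv:2402.08281.

\bibitem[BY]{BY} R.~Bezrukavnikov, Z.~Yun, \emph{On Koszul duality for Kac--Moody groups}, Represent. Theory 17 (2013).

\bibitem[CD]{CD} H.~Chen, G.~Dhillon, \emph{A Langlands dual realization of coherent sheaves on the nilpotent cone}, arXiv:2310.10539.

\bibitem[DLYZ]{DLYZ} G.~Dhillon, Y.~W.~Li, Z.~Yun, X.~Zhu, \emph{Endoscopy for affine Hecke categories}, preprint, 2025.

\bibitem[DT1]{DT1} G.~Dhillon, J.~Taylor, \emph{The universal monodromic Arkhipov--Bezrukavnikov equivalence}, arXiv:2501.14156 (version with integral coefficients).

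\bibitem[DT2]{DT2} G.~Dhillon, J.~Taylor, \emph{Tame local Betti Langlands}, arXiv:2501.14157 (version with integral coefficients).

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory, K.~Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. 153 (2001).

\bibitem[HM]{HM} C.~Heyer, L.~Mann, \emph{6-functor formalisms and smooth representations}, arXiv:2410.13038.

\bibitem[J]{J} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[LMRSW]{LMRSW} Y.~L.~Liu, A.~Mazel-Gee, D.~Reutter, C.~Stroppel, P.~Wedrich, \emph{A braided monoidal $(\infty,2)$-category of Soergel bimodules}, arXiv:2401.02956.

\bibitem[Lu]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Ta]{Ta} J.~Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. 1 (1957).

\bibitem[T]{T} J.~Taylor, \emph{Universal monodromic tilting sheaves}, arXiv:2305.03033.

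\end{thebibliography}

\end{document}
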